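\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\wh}{\widehat}

\title{Decay of the Fourier transform of generic\\ hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every $n$, the decay exponent of the Fourier transform of smooth measures on generic hypersurfaces in $\bR^{n+1}$. It equals $\frac n2-\beta_n$, where $6\beta_n$ is the largest integer $K$ with $K(K+1)/2\le n$. There are exactly eight exceptional dimensions, for which we also give the value. The same numbers govern oscillatory integrals in generic families with $n$ parameters. Arnold computed them for $n\le 10$ and conjectured that $\beta_{k(k+1)/2}=k/6$; our formula proves this conjecture. As an application we find the sharp $L^2$ restriction exponent for generic hypersurfaces.
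\end{abstract}

\section{Introduction}

\subsection{Notations and background}

Consider a closed smooth hypersurface $\Sigma\subset\bR^{n+1}$ with area measure $\rd m$. For a density $\varphi\in C^\infty(\Sigma)$ put
$$
  \wh\mu(\xi)=\int_\Sigma e^{i\xi\cdot p}\varphi(p)\,\rd m(p),\qquad \xi\in\bR^{n+1}.
$$
Let $r(\Sigma)$ be the supremum of those $r$ for which $\wh\mu(\xi)=O(|\xi|^{-r})$ for every $\varphi$. If the Gauss curvature has no zeros, then $r(\Sigma)=n/2$. Zeros of the curvature, however, usually survive small perturbations of $\Sigma$. We determine how much decay they can cost. We prove that
\be
   r(\Sigma)\ \ge\ \frac n2-\beta_n
\label{goal}
\ee
for an open dense set of hypersurfaces, with equality on a nonempty open set.

To define the numbers in \eqref{goal}, write $T_k=k(k+1)/2$. For $l\ge1$ let $K=K(l)$ be the integer with $T_K\le l<T_{K+1}$. Then
\be
   \beta_l=\frac{K(l)}6 ,
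\label{beta}
\ee
with the following eight exceptions:
\be
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
 l&2&4&5&8&9&13&14&20\\ \hline
 \beta_l&\frac14&\frac38&\frac5{12}&\frac{13}{24}&\frac9{16}&\frac{11}{16}&\frac{17}{24}&\frac{27}{32}
\end{array}
\label{exc}
\ee

For $n=2$ the exponent in \eqref{goal} is $3/4$. Erd\H os and Salmhofer \cite{ES} studied this case in connection with quantum diffusion. Under explicit generic assumptions they obtained the rate $3/4$ up to logarithms, with a constant that degenerates near finitely many directions. Cuenin and Schippa \cite{CS} gave a direct proof of the uniform bound, and Ikromov and M\"uller \cite{IM} treated all surfaces of finite type in $\bR^3$.

In higher dimensions the generic case has been approached through the classification of critical points. Uniform estimates were proved by Duistermaat \cite{D} for simple singularities, by Colin de Verdi\`ere \cite{CdV} for parabolic ones and by Karpushkin \cite{Ka} for hyperbolic ones. Together these cover $n\le7$. Other sharp results concern special classes of phases, such as those with nondegenerate third derivatives \cite{Gre}, or hypersurfaces in $\bR^4$ with vanishing Gauss curvature \cite{IT}.

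Section \ref{sec:main} states the results. Section \ref{sec:decay} reduces them to an algebraic statement, the Codimension Estimate. Its proof in Section \ref{sec:codim} is the main part of the paper.

\subsection{Motivation: Arnold's problem on caustics}

Let $f$ be a smooth real function of $n$ variables with a critical point at $x_0$. The \emph{singular index} of this point is the infimum of the numbers $b$ such that
$$
   \int e^{i\lambda f(x)}\psi(x)\,\rd x=O(\lambda^{b-n/2}),\qquad \lambda\to\infty,
$$
for all smooth $\psi$ supported close enough to $x_0$. It measures the amplification of a short wave at a point of a caustic.

Arnold \cite{A} asked for the largest singular index that occurs unavoidably in families of functions with $l$ parameters. He computed it for $l\le10$ from his classification of critical points. He conjectured that it equals $k/6$ when $l=k(k+1)/2$, the extremal critical point being a nondegenerate cubic form, and that it is asymptotic to $\sqrt{2l}/6$; see also \cite[\S6.1]{AGV2}.

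There are two difficulties. No classification of critical points is available for large $l$. Moreover, Varchenko \cite{V} showed that the singular index is not semicontinuous, so the index of a critical point need not control nearby integrals. We therefore work with a semicontinuous complex invariant, the minimal exponent. We bound the codimension of the set where it is small by a recursion that blows up the critical point and counts conditions on the exceptional divisor. Classification is used only for $l\le 9$ and for a few facts about cubic curves and surfaces.

\section{Statement of the main results}\label{sec:main}

\subsection{Theorems on the decay of the Fourier transform}

\begin{theorem}\label{thm:hyp}
Let $n\ge1$ and $r_n=\frac n2-\beta_n$.

(i) For every closed $n$-manifold $M$, the embeddings $M\to\bR^{n+1}$ whose image satisfies $r(\Sigma)\ge r_n$ contain an open dense subset of the space of all $C^\infty$ embeddings.

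(ii) There is a nonempty open set of embeddings of $S^n$ for which $r(\Sigma)=r_n$.
\end{theorem}

The next theorem solves Arnold's problem. We use the Whitney topology on $C^\infty(\bR^n\times\bR^l)$.

\begin{theorem}\label{thm:fam}
Let $n,l\ge1$.

(i) For an open dense set of real $F\in C^\infty(\bR^n\times\bR^l)$, every $\psi\in C_0^\infty(\bR^n\times\bR^l)$ and every $\e>0$,
\be
  \sup_{t\in\bR^l}\Big|\int e^{i\lambda F(x,t)}\psi(x,t)\,\rd x\Big|
   \le C\lambda^{-\frac n2+\beta_l+\e},\qquad\lambda\ge1 .
\label{unif}
\ee

(ii) If $n\ge K(l)$, then for a nonempty open set of $F$ some $F(\cdot,t)$ has a critical point of singular index $\beta_l$.

Hence Arnold's numbers are given by \eqref{beta}, \eqref{exc} for every $l$. In particular $\beta_{k(k+1)/2}=k/6$ for all $k$, and $\beta_l\sim\sqrt{2l}/6$.
\end{theorem}

The restriction problem for generic surfaces was raised in \cite{ES}. For $L^2$ densities we obtain the answer in all dimensions.

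\begin{corollary}\label{cor:res}
Let $p_n=2(r_n+1)/(r_n+2)$. For an open dense set of hypersurfaces in $\bR^{n+1}$, the inequality $\|\wh g\|_{L^2(\Sigma)}\le C\|g\|_{L^p}$ holds for all $1\le p<p_n$. For a nonempty open set of hypersurfaces it fails for all $p>p_n$.
\end{corollary}

\subsection{The Codimension Estimate}

Let $f\not\equiv0$ be a holomorphic germ at $q\in\bC^n$ with $f(q)=0$. Its Bernstein--Sato polynomial is the monic polynomial $b$ of least degree for which
\be
   b(s)f^s={\cal P}(s)f^{s+1}
\label{BS}
\ee
near $q$, for some holomorphic differential operator ${\cal P}(s)$ depending polynomially on $s$. The \emph{minimal exponent} $\alpha(f,q)$ is the negative of the largest root of $b(s)/(s+1)$. We put $\alpha(f,q)=\infty$ if $f(q)\ne0$ or $\rd f(q)\neq0$, and $\alpha(f,q)=0$ if $f\equiv0$. We write
$$
   \alpha(f)=\alpha(f,0),\qquad \beta(f)=\frac n2-\alpha(f).
$$

\begin{theorem}[Codimension Estimate]\label{thm:codim}
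Let $n,l\ge1$ and let $D$ be sufficiently large. In the space of complex polynomials in $n$ variables with terms of degrees $2,\dots,D$, the set $\{\beta(f)>\beta_l\}$ is Zariski closed and has codimension greater than $l$.
\end{theorem}

\subsection{Remarks on the exceptional dimensions}

With $l=T_K+i$ parameters, $0\le i\le K$, one can make the Hessian have corank $K$. On its kernel there is a cubic form, and this alone gives the index $K/6$. The remaining $i$ parameters can be used to give the projective cubic a singular point of index $\beta_{i-1}$, where $\beta_0=0$. Formulas \eqref{beta}, \eqref{exc} say that for $i\ge1$
$$
   \beta_l=\max\Big\{\frac K6,\ \frac{K+1}8+\frac{\beta_{i-1}}4\Big\}.
$$
The second term is larger in eight cases only. Most of the proof consists in showing that a smaller corank never does better, however degenerate the higher order terms are.

Our results identify the exponents. We do not address the endpoints $\e=0$ in \eqref{unif} and $p=p_n$ in Corollary \ref{cor:res}.

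\section{Proof of Theorems \ref{thm:hyp} and \ref{thm:fam}}\label{sec:decay}

\subsection{Properties of the minimal exponent}

We use the following known facts about polynomials. Throughout, $a>0$.

\begin{itemize}
\item[(M1)] The minimal exponent is invariant under holomorphic coordinate changes and multiplication by units. If $f(0)=g(0)=0$, then $\alpha(f(x)+g(y))=\alpha(f)+\alpha(g)$ \cite{S2,MSS}. Also $\alpha(x^d)=1/d$ for $d\ge2$, and $\alpha(x^\gamma)\ge1/\max_i\gamma_i$ for a nonconstant monomial.
\item[(M2)] Restriction to a smooth subvariety through $q$ does not increase $\alpha(f,q)$ \cite[Theorem E]{MP2}.
\item[(M3)] For a finite dimensional space $V$ of polynomials, the set $\{(f,q):\alpha(f,q)<a\}$ is Zariski closed in $V\times\bC^n$ \cite[Theorem E]{MP2}.
\item[(M4)] If a hypersurface in a Zariski open subset of $\bP^k$ has minimal exponent at least $a$ at every point, then so does its general hyperplane section. This is the generic restriction theorem for Hodge ideals \cite{MP1}, combined with \cite[Corollary C]{MP2}; for $a\le1$ it is Bertini's theorem for log canonical pairs.
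\end{itemize}
Assign weights to the variables. The part of $f$ of lowest weight is a limit of rescalings of $f$, so (M3) gives
\begin{itemize}
\item[(M5)] $\alpha(f)$ is at least the minimal exponent of the lowest weight part of $f$. In particular, taking generic weights, $\alpha(f)\ge1/d$ if $f\ne0$ has degree at most $d$ in each variable.
\end{itemize}

\subsection{The upper bounds}

The first lemma is classical.

\begin{lemma}\label{lem:ind}
If $f$ is a real polynomial with $f(0)=0$ and $0<a<\alpha(f)$, then $I(\lambda)=\int e^{i\lambda f}\psi\,\rd x=O(\lambda^{-a})$ for all smooth $\psi$ supported near $0$.
\end{lemma}

{\it Proof.} The integral has an asymptotic expansion in terms $\lambda^{-\gamma}(\log\lambda)^j$ with $\gamma>0$ \cite[Chapter 7]{AGV2}. Each exponent that occurs gives a pole at $s=-\gamma$ of the continuation of
$$
  \int_0^\infty\lambda^{-s-1}I(\lambda)\,\rd\lambda=\Gamma(-s)e^{-i\pi s/2}\int(f+i0)^s\psi\,\rd x .
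$$
The distribution $(f+i0)^s$ satisfies \eqref{BS}. The right side of that equation vanishes at $s=-1$, because ${\cal P}(-1)1=0$, so the factor $s+1$ of $b(s)$ produces no pole. By iteration, $(f+i0)^s$ is holomorphic for $\mathrm{Re}\,s>-\alpha(f)$. $\;\Box$

\medskip
We pass to uniform bounds by taking high moments in the parameter.

\begin{lemma}\label{lem:unif}
Let $F(x,t)$ be smooth and real, and let $\psi(x,t)$ be smooth with compact support. Suppose that at each point of $\mathrm{supp}\,\psi$ where $\nabla_xF=0$, the germ of $F(\cdot,t)$ minus its critical value has finite Milnor number and is equivalent to a polynomial with $\alpha\ge a$. Then $\sup_t|\int e^{i\lambda F}\psi\,\rd x|\le C_\e\lambda^{-a+\e}$ for $\lambda\ge1$.
\end{lemma}

{\it Proof.} Fix $\e$. By a partition of unity and nonstationary phase, we may assume that $\psi$ is supported in an arbitrarily small neighborhood of a critical point, say $(0,0)$. By the versality theorem \cite[Chapter 8]{AGV1}, a $t$-dependent change of coordinates turns $F$ into $P(x,u(t))+c(t)$. Here $P$ is a real polynomial, $u(0)=0$, $P(0,0)=0$ and $\alpha(P(\cdot,0))\ge a$. We treat $v=(u,t)\in\bR^d$ as an independent variable and insert a cutoff in $u$. It then suffices to bound
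$$
   J(v)=\int e^{i\lambda P(x,u)}\psi_1(x,v)\,\rd x
$$
for a smooth $\psi_1$ supported near $0$.

For an integer $q$, the moment $\int|J|^{2q}\rd v$ is an oscillatory integral with phase $\Phi=\sum_{j\le q}[P(x_j,u)-P(x_j',u)]$. Restricting to $v=0$ and using (M1), (M2), we get $\alpha(\Phi)\ge2qa$. If the support is small enough, Lemma \ref{lem:ind} gives $\int|J|^{2q}\rd v\le C\lambda^{1-2qa}$. Since $|\nabla J|\le C\lambda$, we have $|J|\ge\frac12\|J\|_\infty$ on a ball of radius $c\|J\|_\infty/\lambda$. Hence
$$
   \|J\|_\infty^{2q+d}\le C\lambda^{d+1-2qa}.
$$
The claim follows by choosing $q$ large. $\;\Box$

\medskip
{\it Proof of part (i) of both theorems.} Let $Z$ be the set of real polynomials with terms of degrees $2,\dots,D$ that have $\beta>\beta_l$ or Milnor number at least $D$. The second condition is algebraic, and its codimension tends to infinity with $D$. A germ with Milnor number less than $D$ is equivalent to its $D$-jet. (For these two facts see \cite{AGV1}.) By Theorem \ref{thm:codim}, for large $D$ the set $Z$ is a real algebraic set of codimension greater than $l$. As a set of jets it is invariant under coordinate changes and nonzero scalar multiples.

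By Thom's transversality theorem, for an open dense set of families $F$ no critical point of any $F(\cdot,t)$ has its jet, modulo constants, in $Z$. Lemma \ref{lem:unif} gives \eqref{unif}.

For hypersurfaces take $l=n$, and write $\Sigma$ near $p$ as the graph of a function $f_p$ over its tangent plane. The condition that the $D$-jet of $f_p$ lies in $Z$ defines a closed semialgebraic set of codimension greater than $n$ in the jets of immersions. An open dense set of embeddings avoids it. For a unit vector $\omega$, the critical germs of $p\mapsto\omega\cdot p$ are of the form $\pm f_p+\mathrm{const}$. So Lemma \ref{lem:unif}, with $\omega$ as the parameter, gives \eqref{goal}. $\;\Box$

\subsection{The lower bounds}

\begin{lemma}\label{lem:low}
For each $l$ there are real polynomials $g,h_1,\dots,h_l$ in $K=K(l)$ variables with the following properties. We have $g=O(|y|^3)$, $h_i=y_i$ for $i\le K$, and $h_i=O(|y|^2)$ for $i>K$. Every smooth family close to $g+\sum t_ih_i$ near the origin contains a critical point of singular index $\beta_l$.
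\end{lemma}

{\it Proof.} For $l=2,4,5,8,9$ this is due to Arnold \cite{A}. One takes a quasi-homogeneous real form of $A_3$, $D_5$, $E_6$, $Q_{10}$, $S_{11}$ respectively. The $h_i$ are the $l$ monomials of weight strictly between $0$ and $1$ in a monomial basis of the local algebra.

For the other $l$ we use the following observation. Let $C$ be the cubic part of $g$, and suppose that the $\partial_iC$ are linearly independent. Let $S\ni C$ be a submanifold of the real cubic forms, of codimension at most $l-T_K$. Among the 3-jets without constant term, $S$ has codimension at most $K+l$, and the $2K$ jets $y_i,\partial_ig$ are independent modulo its tangent space. We can therefore choose $h_{K+1},\dots,h_l$ so that the 3-jet of $g+\sum t_ih_i$, as a function of $(y,t)$, is transversal to $S$ at the origin. Every nearby family then contains a germ close to $g$ whose 3-jet lies in $S$.

If $l$ is not in \eqref{exc}, take $g=\sum y_i^3$ and let $S$ consist of all cubic forms. A germ with nondegenerate cubic part has an expansion starting at order $\lambda^{-K/3}$. The leading coefficient depends continuously on the cubic part. For $g$ it is a nonzero multiple of $\mathrm{Ai}(0)^K\psi(0)$. So the index is $K/6$.

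For $l=13,14,20$ let $C(x_0,x)=x_0^3P(x/x_0)$ and $g=C+x_0^4$, where
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|c|c}
 l& \quad P&\mbox{type}&\alpha_0=\alpha(P)\\ \hline
 13&\pm x_1^2+x_1^3+x_2^2+x_2x_3^2&A_3&5/4\\
 14&\pm x_1^2+x_2^3+x_3^3&D_4&7/6\\
 20&\pm x_1^2+x_1^3+x_2^2+x_2x_3^2+x_3x_4^2&D_5&13/8
\end{array}
$$
In each case $x=0$ is the only singular point of the projective cubic. Its local algebra is spanned by monomials of degree at most 3, so the cubic forms give a versal deformation of it. Hence the nearby cubics with a singular point of the same real type form a manifold $S$ of codimension $3,4,5$ respectively, which is $l-T_K$.

Consider a germ close to $g$ with 3-jet in $S$, and blow up the origin. The phase becomes $\sigma^3G$ and the measure acquires the factor $|\sigma|^{K-1}$. Away from the singular point, either $G\ne0$ or $(\sigma,G)$ is part of a coordinate system. These regions contribute $O(\lambda^{-K/3})$. Near the singular point $\partial_\sigma G>0$. There, in suitable coordinates, the phase is a positive unit times $\sigma^3(P_0(y)+\sigma)$, where $P_0$ is the quasi-homogeneous normal form of $P$. A weighted rescaling removes the unit.

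The integral over $y$ is a symbol in $\lambda\sigma^3$ with leading term $c_\pm\psi(0,\sigma)|\lambda\sigma^3|^{-\alpha_0}$ for $\pm\sigma>0$, where $c_\pm=\int e^{\pm iP_0}\rd y$. Substitute $\sigma=\lambda^{-1/4}s$ and integrate by parts once in $|s|>1$. Since $0<K-3\alpha_0<1$, dominated convergence shows that the whole integral is
$$
  \lambda^{-(K+\alpha_0)/4}\Big(2\,\mathrm{Re}\,c_+\cdot\psi(0)\int_0^\infty e^{is^4}s^{K-3\alpha_0-1}\rd s+o(1)\Big).
$$
The $s$-integral is nonzero. So is $c_+$, because the oscillatory integrals of $e^{iy^d}$ over $\bR$ and of $e^{i(y_1^2y_2-y_2^4)}$ over $\bR^2$ do not vanish. Changing the sign of $x_1^2$ multiplies $c_+$ by $\pm i$, so we can arrange $\mathrm{Re}\,c_+\ne0$. The index is then $\frac K2-\frac{K+\alpha_0}4$, which equals $\frac{11}{16},\frac{17}{24},\frac{27}{32}$ in the three cases. $\;\Box$

\medskip
Adding squares of new variables does not change singular indices. Thus Lemma \ref{lem:low} and the splitting lemma with parameters prove Theorem \ref{thm:fam}(ii).

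For Theorem \ref{thm:hyp}(ii) let $l=n$, and let $\Sigma$ contain a piece of the graph of
$$
   f(y,z)=g(y)+\sum_{i=K+1}^n(z_i-h_i(y))^2 .
$$
In the coordinates $z_i'=z_i-h_i(y)+t_i/2$, the family $f+t\cdot(y,z)$ becomes $g+\sum t_ih_i+|z'|^2$, up to a function of $t$. Hence every nearby hypersurface has a point where $f_p$ has singular index $\beta_n$, and so $r(\Sigma)\le r_n$. We intersect this open set with the one from part (i). $\;\Box$

\subsection{Proof of Corollary \ref{cor:res}}

By Greenleaf's theorem \cite{Gr}, decay of order $r$ implies the restriction inequality with $p=2(r+1)/(r+2)$. This proves the first statement.

Call weights $w_i\in[\frac14,\frac12]$ \emph{admissible} for a germ $f$ if, in some real linear coordinates, all its Taylor monomials have weight at least 1. Then $|f|\le C\delta$ on the box $|x_i|\le\delta^{w_i}$. Knapp's example shows that the restriction inequality for the graph of $f$ forces $p\le2(|w|+1)/(|w|+2)$, where $|w|=\sum w_i$.

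The weights $\frac13$ on the kernel of the Hessian and $\frac12$ on a complement are always admissible. They give $|w|=r_n$ when $n$ is not exceptional. Suppose next that the cubic form on the kernel has a real projective singular point, with admissible weights $w_i'$. Then we may replace the weights $\frac13$ by $\frac14$ in the direction of that point and by $(1+w_i')/4$ in the others. For $n=2$ the kernel is a line on which the cubic vanishes, and it gets the weight $\frac14$. For $n=4,5,8,9,13,14,20$ the singular point has type $A_1,A_2,A_2,A_3,A_3,D_4,D_5$. Applying the rule successively gives $|w|=r_n$ in every case. $\;\Box$

\section{Proof of the Codimension Estimate}\label{sec:codim}

\subsection{A homogeneity lemma}

The next lemma bounds the minimal exponent at the origin by its values on a blow-up. For homogeneous polynomials and $\theta=0$ it is well known; see \cite{S3} and the references there. The variable of negative weight is what allows higher order terms to be used. The proof works with the lowest Hodge piece of the vanishing cycles, as do \cite{MP2,DLY}.

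\begin{lemma}\label{lem:hom}
Let $F(x,u)$ be a polynomial on $\bC^k\times\bC$ with
$$
  \sum_iw_ix_i\partial_iF-\theta u\partial_uF=F,\qquad w_i>0,\quad\theta\ge0 .
$$
Suppose that $0<a\le|w|-\theta$ and $\alpha(F,(x,0))\ge a$ for all $x\ne0$. Then $\alpha(F,q)\ge a$ for all $q$ near the origin.
\end{lemma}

{\it Proof.} The flow of the vector field above preserves minimal exponents. It moves a point near the origin with $x\ne0$ to a point with $|x|=1$, without increasing $|u|$. By (M3) and compactness, $\alpha(F,q)\ge a$ for all $q$ near the origin outside $\{x=0\}$. By (M3) it remains to exclude $\alpha:=\alpha(F,0)<a$.

We recall some facts from \cite{S2} and \cite[\S1.1]{MSS}. The $\cal D$-module ${\cal O}[\partial_t,\partial_t^{-1}]\delta$, where $\delta=\delta(t-F)$, carries the decreasing microlocal filtration $V^\gamma$, and $\partial_t^{-1}V^\gamma=V^{\gamma+1}$. The operator $s=-\partial_tt$ commutes with $\cal D$, and $s+\gamma$ is nilpotent on $\mathrm{gr}_V^\gamma$. We have $\delta\in V^\gamma$ near $q$ if and only if $\gamma\le\alpha(F,q)$.

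Let $M=\mathrm{gr}_V^\alpha$, with the filtration $M_j$ induced by $\bigoplus_{i\le j}{\cal O}\partial_t^i\delta$. Up to a shift, $(M,M_j)$ is a direct summand of the filtered $\cal D$-module underlying a mixed Hodge module. So for each coordinate $z$ it has a Kashiwara--Malgrange filtration $U^\gamma$ such that $\partial_zz-\gamma$ is nilpotent on $\mathrm{gr}^\gamma_U$ and the maps
\be
  z:M_j\cap U^\gamma\to M_j\cap U^{\gamma+1}\ \ (\gamma>0),\qquad
  \partial_z:M_{j-1}\mathrm{gr}_U^{\gamma+1}\to M_j\mathrm{gr}_U^{\gamma}\ \ (\gamma<0)
\label{reg}
\ee
are bijective (\cite[\S3.2]{S1}, \cite[(1.1.6), (1.1.7)]{MSS}).

Let $v\in M_0$ be the class of $\delta$. It is nonzero at the origin and supported in $\{x=0\}$. Since $\partial_t^{-1}\delta\in V^{\alpha+1}$, we have $M_{-1}=0$. The second map in \eqref{reg} then shows that $v\in U^0$ for every coordinate.

Take $z=x_i$. The element $x_iv\in M_0\cap U^1$ is annihilated by a power of $x_i$. By the first map in \eqref{reg}, $x_iv=0$. The homogeneity of $F$ gives
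$$
  \Big(\sum_i w_i\partial_ix_i-\theta\partial_uu\Big)\delta=(s+|w|-\theta)\delta .
$$
Hence $v$ is a generalized eigenvector of $\theta\partial_uu$ with eigenvalue $\alpha-|w|+\theta$.

Now take $z=u$. By \eqref{reg} and Krull's intersection theorem, $\bigcap_\gamma (M_0\cap U^\gamma)=0$ at the origin. So $v$ has a nonzero class in $\mathrm{gr}_U^\gamma$ for some $\gamma\ge0$, and its eigenvalue is $\theta\gamma\ge0$. Thus $\alpha\ge|w|-\theta\ge a$, a contradiction. $\;\Box$

\subsection{Rules for counting conditions}

A polynomial $f$ in $k$ variables is called \emph{$K$-bad} if $\beta(f)>K/6$, that is, if
$$
   \alpha(f)<a:=\frac k2-\frac K6 .
$$
This requires $k>K/3$. In this subsection $K$ may be any real number. We denote the codimension of the $K$-bad polynomials in $k$ variables by
$$
\begin{array}{ll}
 h_e(k,K)&\mbox{among the forms of degree $e$,}\\
 p_e(k,K)&\mbox{among the polynomials with terms of degrees $2,\dots,e$,}\\
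 c(k,K)&\mbox{among those with terms of degrees $3,\dots,D$,}\\
 c'(k,K)&\mbox{among those with terms of degrees $4,\dots,D$.}
\end{array}
$$

We constantly use the following \emph{slicing principle}. Let $W$ be a Zariski closed subset of a vector space, invariant under a linear $\bC^*$-action with positive weights. All its components contain $0$. So for every linear subspace $L$, the codimension of $W$ is at least that of $W\cap L$ in $L$. In particular it is at least $\dim L$ if $W\cap L=\{0\}$.

This applies to each of the four bad sets above, and gives for instance $p_e\ge p_3$ for $e\ge3$. It also applies to the higher order terms of the bad polynomials with a prescribed initial form of degree $e$, by the action $f\mapsto t^{-e}f(tx)$.

The quadratic forms of corank $k$ have codimension $T_k$. Prescribe such a form, and slice by the polynomials in the variables of its kernel. By (M1), in any number of variables,
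\be
  \mathrm{codim}\,\{\mbox{$K$-bad polynomials of corank $k$}\}\ \ge\ T_k+c(k,K),
\label{corank}
\ee
and the set is empty unless $k>K/3$. Among polynomials of degree at most 3, the same holds with $h_3$ in place of $c$.

\begin{lemma}\label{lem:rules}
Let $k\ge2$, $k>K/3$ and $D\ge6$. Omitted arguments are $(k,K)$.

(a) We have $c\ge h_3+c'$ and $c'\ge h_4+\dots+h_D$.

(b) If $e\ge3$ and $ea\le k$, then $h_e\ge1+\lfloor k-ea\rfloor+p_e(k-1,K-3)$.

(c) Let $N$ be a positive integer with $3a\le k-1/N$. Let $E_N$ be the span of the monomials $u^{Ni}y^\gamma$ on $\bC\times\bC^{k-1}$ with $0\le i\le3$ and $|\gamma|\le3+i$, other than $1,y_1,\dots,y_{k-1}$. Then $c-1$ is at least the codimension of $\{\alpha<a\}$ in $E_N$. In particular,
\be
   c(k,K)\ge2+p_3(k,K)\qquad\mbox{if }k\le K-2 .
\label{blow}
\ee

(d) The cubic part of a bad polynomial of order at least 3 is bad. For a bad cubic form $C$, let $\phi(C)$ be the codimension of the bad polynomials among those with cubic part $C$. Then $\phi(C)\ge\phi(C')$ for every $C'$ in the closure of the $GL_k$-orbit of $C$. In particular,
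$$
 \phi(C)\ge\begin{cases}c'(k,K)&\mbox{always,}\\
   c'(k-1,K-1)&\mbox{if }C\ne0,\\
   c'(k-2,K-2)&\mbox{if $C$ is reduced.}\end{cases}
$$
The non-reduced cubic forms have codimension $\binom{k+2}3-2k+1$.
\end{lemma}

{\it Proof.} (a) A closed cone of codimension $h$ meets a general subspace of dimension $h$ only at $0$. Choose such a subspace for each summand on the right. By (M3) and rescaling, no nonzero element of their direct sum is bad.

(b) Let $g$ be a bad form of degree $e$, and let $Y\subset\bP^{k-1}$ be the set of points where its exponent is less than $a$. Put $k_1=\lceil ea\rceil$. We claim that $Y$ is nonempty and $\dim Y\ge k-k_1$. Otherwise a general linear subspace $\bP^{k_1-1}$ misses $Y$. By (M4) and Lemma \ref{lem:hom} with $\theta=0$, the restriction of $g$ to $\bC^{k_1}$ then has exponent at least $a$. This contradicts (M2).

Dehomogenization at a given point of $\bP^{k-1}$ identifies the forms of degree $e$ with all polynomials of degree at most $e$ in $k-1$ variables. Since $a=\frac{k-1}2-\frac{K-3}6$, the condition that this point lies in $Y$ has codimension $k+p_e(k-1,K-3)$. Counting pairs (point, form), we obtain
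$$
   h_e\ge k+p_e(k-1,K-3)-(k-1)+(k-k_1).
$$

(c) Let $g=g_3+\dots+g_D$ be bad. Apply Lemma \ref{lem:hom} to $F(x,u)=u^{-3N}g(u^Nx)$, with $w_i=\frac13$ and $\theta=\frac1{3N}$. For $u\ne0$ we have $\alpha(F,(0,u))=\alpha(g)<a$. Hence $\alpha(F,(x,0))<a$ for some $x\ne0$. Choose linear coordinates with $x=(1,0,\dots,0)$. By (M1), the condition says that
$$
   G(y,u)=\sum_{i\ge0}u^{Ni}g_{3+i}(1,y)
$$
has $\alpha(G)<a$. For fixed $x$, the linear map $g\mapsto G$ is injective, and its image contains $E_N$ and $1,y_1,\dots,y_{k-1}$. By slicing, the condition has codimension at least $k$ plus its codimension in $E_N$. The point $[x]$ has $k-1$ parameters, which proves the first claim. If $k\le K-2$ we may take $N=1$, and $E_1$ contains $u$ and all monomials of degrees 2 and 3. This gives \eqref{blow}.

(d) The first statement follows from (M5). The fibers over cubic forms are weighted cones, so their dimension is the local dimension at the vertex. This is upper semicontinuous in $C$. The orbit closure of $C$ contains the restrictions of $C$ to linear subspaces, regarded as forms in $k$ variables. So it contains $0$; it contains $x_1^3$ if $C\ne0$; and it contains $x_1^3+x_2^3$ if $C$ is reduced. Slice by the polynomials in the remaining variables and use (M1). Finally, the forms $\ell^2\ell'$ with $\ell,\ell'$ linear make up a variety of dimension $2k-1$. $\;\Box$

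\subsection{The estimate for cubic polynomials}

For an integer $K\ge0$ write
$$
   K=3m-\nu,\qquad \nu\in\{1,2,3\}.
$$
Thus $m$ is the least possible corank of a $K$-bad polynomial. Define
$$
   A(K)=\binom{m+2}3+m(m+2-\nu),\qquad B(K)=\min\{A(K),T_{K+1}\},
$$
and put $A=B=0$ for $K<0$. We have
\be
   A(K)-A(K-3)=T_m+2m+1-\nu,\qquad T_{K+1}-T_{K-2}=3K .
\label{incr}
\ee
For $2\le m\le11$ the first increment is at most the second. Hence $B(K)=A(K)$ for $m\le11$. The first values are
$$
\begin{array}{c|ccccccccccccccc}
K&0&1&2&3&4&5&6&7&8&9&10&11&12&13&14\\ \hline
B&1&2&3&6&8&10&16&19&22&32&36&40&55&60&65
\end{array}
$$

\begin{lemma}\label{lem:cubic}
If $n>m$, then $p_3(n,K)\ge B(K)$.
\end{lemma}

{\it Proof.} We use induction on $K$ and consider each corank $k\ge m$. If $k>K$, the codimension is at least $T_{K+1}$.

Let $k=m$. Write the quadratic part as $z_1^2+\dots+z_{n-m}^2$, and let $y\in\bC^m$ be the remaining variables. We slice by the cubics $C(y)+z_1q(y)$. If $\nu\ge2$ we omit the squares $y_i^2$ from $q$. If $\nu=3$ we also omit the cubes $y_i^3$ from $C$. Completing the square in $z_1$ leaves $C-q^2/4$. For $(C,q)\neq0$ this is a nonzero polynomial of degree at most $6/\nu$ in each variable. By (M5) its exponent is at least $\nu/6=m/2-K/6$, so it is not bad. The codimension is therefore at least
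$$
   T_m+\binom{m+2}3+T_m-(\nu-1)m=A(K).
$$

Let $m<k\le K$. By Lemma \ref{lem:rules}(b) and induction, the codimension is at least
$$
   T_k+1+\Big\lfloor\frac{K-k}2\Big\rfloor+B(K-3)\ \ge\ T_m+2m+B(K-3),
$$
since the left side is smallest for $k=m+1$. If $B(K-3)=A(K-3)$, this is at least $A(K)$ by \eqref{incr}. Otherwise $m\ge13$, so $T_m+2m\ge9m\ge3K$, and it is at least $T_{K+1}$. $\;\Box$

\medskip
Together with Lemma \ref{lem:rules}(b), this gives
\be
   h_e(k,K)\ge1+\lfloor k-ea\rfloor+B(K-3)\qquad\mbox{if } k>m,\ \ 3\le e\le k/a .
\label{he}
\ee
The degrees $e=3,4,5$ are allowed when $k\le K$, $k\le 2K/3$, $k\le5K/9$ respectively.

For $k=m$ we use Lemma \ref{lem:rules}(b) with $p_3(1,0)=1$, $p_3(1,1)=2$ and $p_3(2,3)=5$. In the last case the bad polynomials are the cubes of linear forms. Summing over the allowed degrees $e\ge4$, we find
\be
\begin{array}{lll}
 c'(2,3)\ge2,& c'(2,4)\ge9,& c'(3,6)\ge18,\\
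 c'(4,7)\ge9,& c'(4,8)\ge33,& c'(5,9)\ge34 .
\end{array}
\label{small}
\ee
Also $c'(2,5)\ge39$, by (M5) and slicing with the monomials of degree at most 6 in each variable.

\subsection{The estimate of $c(k,K)$}

\begin{proposition}\label{prop:main}
Let $K\ge4$ be an integer and $m\le k\le K$. If $K\le5$, assume also that $k<K$. Then, for $D$ large,
\be
    T_k+c(k,K)\ \ge\ T_{K+1}.
\label{main}
\ee
\end{proposition}

Eight pairs need separate arguments, which are given in Section \ref{sec:tech}.

\begin{lemma}\label{lem:tech}
Inequality \eqref{main} holds for $(k,K)=(3,5)$, and for $k=K-1$ with $4\le K\le10$.
\end{lemma}

{\it Proof of Proposition \ref{prop:main}.} We divide the remaining pairs into four cases.

\medskip\noindent
{\it Case 1: $k\ge K-1$.} By \eqref{he}, $c\ge1+B(K-3)$. We have $B(3)=6$ and $B(8)=22$, and $B$ increases by at least 2 at each step from $B(3)$ on. So $c\ge K+1$ for $K\ge6$, and $c\ge2K+1$ for $K\ge11$. These are the bounds required for $k=K$ and $k=K-1$.

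\medskip\noindent
{\it Case 2: $2K/3\le k\le K-2$.} By \eqref{blow} and Lemma \ref{lem:cubic}, $c\ge2+B(K)$. We may assume that $B(K)=A(K)$. The least $k$ in this range is $2m+1-\nu$, and for it
$$
   T_k+2+A(K)-T_{K+1}=\tfrac16(m+1)(m-3)(m-4)\ge0 .
$$

\medskip\noindent
{\it Case 3: $m<k<2K/3$.} We add the bounds \eqref{he}, using Lemma \ref{lem:rules}(a). The degrees 3 and 4 give $T_k+c\ge T_{m+1}+2+2B(K-3)$. This suffices for $K\ge18$. Indeed $2T_{K-2}\ge T_{K+1}$, and for $m\ge7$
$$
   T_{m+1}+2+2A(K-3)-T_{K+1}\ \ge\ 3+\tfrac13m(m+1)(m-7)>0,
$$
with equality in the first step when $\nu=1$.

Let $9\le K\le17$. If $k\le5K/9$, three degrees give $T_k+c\ge T_{m+1}+3+3B(K-3)$. If $k>5K/9$, we use $T_k+2+\lfloor(K-k)/2\rfloor+2B(K-3)$, which increases with $k$. The resulting lower bounds are
$$
\begin{array}{c|ccccccccc}
K&9&10&11&12&13&14&15&16&17\\ \hline
k\le5K/9&66&75&84&120&132&144&196&211&226\\
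k>5K/9&&&&96&112&121&160&170&190\\ \hline
T_{K+1}&55&66&78&91&105&120&136&153&171
\end{array}
$$
For $(k,K)=(4,8)$ we have $T_4+h_3+c'\ge10+11+33\ge T_9$.

Apart from $(3,5)$, four pairs remain. For them we use Lemma \ref{lem:rules}(d), \eqref{he} and \eqref{small}. Each entry below bounds the codimension of the bad cubics of the given kind, plus $\phi$.
$$
\begin{array}{c|ccc|c}
(k,K)&C\mbox{ reduced}&C\ne0\mbox{ non-reduced}&C=0&T_{K+1}-T_k\\ \hline
(4,7)&10+39&13+18&20+9&26\\
(5,8)&12+18&26+9&35&30\\
(6,10)&22+33&45&56&45\\
(7,11)&25+34&71&84&50
\end{array}
$$

\medskip\noindent
{\it Case 4: $k=m$.} Here $a=\nu/6$. Slicing with the monomials of degree at most $6/\nu$ in each variable gives
$$
   T_m+c\ge(1+6/\nu)^m-1-m .
$$
For $K\ge4$ this is at least $T_{K+1}$, except when $K=4$ or $K=6$. In these two cases Lemma \ref{lem:rules}(a),(b) and \eqref{small} give $T_2+c(2,4)\ge3+4+9>T_5$ and $T_3+c(3,6)\ge6+7+18>T_7$. $\;\Box$

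\subsection{Proof of Theorem \ref{thm:codim}}

The set is closed by (M3). For $l\le9$ we use Arnold's classification \cite[Chapter 15]{AGV1}. Outside a set of codimension 10, a germ is simple, parabolic, hyperbolic, or of type $Q_{10}$, $Q_{11}$, $S_{11}$ or $Z_{11}$. The parabolic and hyperbolic classes have codimension at least 6, and $\beta\le\frac12$ by (M5) and Lemma \ref{lem:hom}. The other classes are semi-quasi-homogeneous, so $\alpha$ is at least the sum of the weights. These are the numbers from which Arnold's table is computed, and they give $\beta\le\beta_l$ on every class of codimension at most $l$.

Let $l\ge10$ and $K=K(l)\ge4$. A polynomial with $\beta>\beta_l$ is $K$-bad. Those of corank greater than $K$ have codimension at least $T_{K+1}>l$. By \eqref{corank} and Proposition \ref{prop:main}, the same is true for every other corank, except corank $K$ when $K=4$ or $5$.

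For these two cases we need the following lower bounds on codimensions among the polynomials $P$ with terms of degrees 2 and 3, in $n=3$ or $4$ variables:
\be
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 \mbox{condition}&\beta>\frac16&\beta>\frac14&\beta>\frac13&\beta>\frac38,\ n=4\\ \hline
 \mbox{codimension}&2&3&4&5
\end{array}
\label{fine}
\ee
In corank 1 write $P=\frac12z\cdot z+b_0y^3+y^2\,b\cdot z+yQ(z)+C(z)$ with $z\in\bC^{n-1}$. Eliminating $z$ leaves
$$
   b_0y^3-\tfrac12(b\cdot b)y^4+Q(b)y^5-\big(C(b)+\ast\big)y^6+\dots,
$$
where $\ast$ depends only on $b$ and $Q$. The conditions $\beta>\frac16,\frac14,\frac13$ say that the first one, two, four coefficients vanish. The four equations are independent where $b\ne0$, while $b_0=0$, $b=0$ are $n$ conditions. Together with the corank condition, this gives \eqref{fine}.

Corank 2 has codimension 3. There $\beta>\frac13$ requires the cubic on the kernel to be non-reduced. This defines an irreducible set of codimension 4. The set contains $\sum z_i^2+y_1^2y_2+z_1y_2^2$, which has type $D_5$ and $\beta\le\frac38$, so $\beta>\frac38$ is a further condition. Larger coranks have codimension at least 6. This proves \eqref{fine}.

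By Lemma \ref{lem:rules}(b) and \eqref{fine}, $T_4+c(4,4)\ge13$ and $T_5+c(5,5)\ge20$. This settles $10\le l\le12$ and $15\le l\le19$.

For $l=13,14,20$ we apply Lemma \ref{lem:rules}(c) with $k=K(l)$ and $a=k/2-\beta_l$, that is, with
$$
   (k,a,N)=(4,\tfrac{21}{16},16),\quad(4,\tfrac{31}{24},8),\quad(5,\tfrac{53}{32},32).
$$
In each case $3a=k-1/N$. We slice $E_N$ by the polynomials $P(y)+b_1u^N+b_2u^{2N}$. By (M1), $\alpha<a$ forces $\beta(P)$ to exceed the following values:
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 l&b_1\ne0&b_1=0,\ b_2\ne0&b_1=b_2=0\\ \hline
 13&\frac14&\frac16&\frac16\\
 14&\frac13&\frac14&\frac16\\
 20&\frac38&\frac13&\frac13
\end{array}
$$
By \eqref{fine}, the codimensions in $E_N$ are at least $3,4,5$. Adding $1+T_k$ gives $14,15,21$, each greater than the corresponding $l$. $\;\Box$

\subsection{Proof of the technical lemma}\label{sec:tech}

We prove Lemma \ref{lem:tech}. By (M5) and Lemma \ref{lem:hom}, we have $\alpha(f)\ge a$ if there are positive weights with sum at least $a$ such that all monomials of $f$ have weight at least 1, and the \emph{principal part} (the part of weight 1) has exponent at least $a$ away from the origin. We check the last condition on transversal slices, using (M2). The bound $\phi(C)\ge\dim L$ follows once $C+h$ passes this test for all nonzero $h\in L$.

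\medskip\noindent
{\it The pair $(3,4)$.} Here $a=\frac56$ and we need $c\ge9$. The bad cubics have codimension at least 3, by \eqref{he}. The non-reduced ones are the orbits of $x^2y$, $x^3$ and $0$, of codimensions 5, 7 and 10. We have $\phi(x^3)\ge c'(2,3)\ge2$. So it suffices to prove $\phi(x^3+y^3)\ge6$ and $\phi(x^2y)\ge4$.

For $x^3+y^3$ take $L=\langle z^4,xz^3,yz^3,z^5,xz^4,yz^4,z^6\rangle$. We use the weights $(\frac13,\frac13,t)$, with the largest $t\in\{\frac14,\frac29,\frac15,\frac16\}$ for which a term of $h$ has weight 1. The principal part has no singular point on $z=0$ except the origin. On $z=1$ it is $x^3+y^3$ plus a nonzero affine function. A singular point then has $(x,y)\ne0$, so its exponent is at least $\frac12+\frac13$.

For $x^2y$ take
$$
   h=b_1(z^4+y^5)+b_2yz^3+b_3(y^2z^2+z^5)+b_4(xz^3+y^3z),
$$
with the following weights for $(x,y,z)$:
$$
\renewcommand{\arraystretch}{1.3}
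\begin{array}{l|c|c}
 &\mbox{weights}&\mbox{sum}\\ \hline
 (b_1,b_2)\ne0,\ (b_2,b_3,b_4)\ne0&(3,2,2)/8&7/8\\
 \mbox{only }b_1\ne0&(8,4,5)/20&17/20\\
 b_1=b_2=0,\ b_3b_4\ne0&(5,4,3)/14&6/7\\
 \mbox{only }b_3\ne0&(7,6,4)/20&17/20\\
 \mbox{only }b_4\ne0&(7,5,4)/19&16/19
\end{array}
$$
In the first row the principal part is $x^2y+q(y,z)$, where the quartic $q$ is neither a fourth power nor divisible by $y^2$. Away from the origin its transversal singularities are at worst $A_2$, with exponent $\frac56$. In the other rows the principal part has an isolated singularity, or transversal type $A_1$ along the $y$-axis. All the sums exceed $\frac56$.

\medskip\noindent
{\it The pair $(3,5)$.} Here $a=\frac23$ and we need $c\ge15$. Reduced cubics are not bad, and $7+\phi(x^3)\ge7+c'(2,4)\ge16$.

For $x^2y$ let $L$ be spanned by the twelve monomials $y^iz^{e-i}$ with $i\le3$ and $4\le e\le6$. If $e$ is the lowest degree in $h$, give $y,z$ the weight $1/e$ and $x$ the weight $(e-1)/(2e)$. The sum is at least $\frac34$. The transversal singularities are $A_j$ with $j\le5$, or $D_4$, and all have exponent at least $\frac23$. So $5+\phi(x^2y)\ge17$.

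Finally, $10+\phi(0)\ge10+h_4(3,5)\ge11+p_4(2,2)$, and $p_4(2,2)\ge4$. To see the last bound in corank 1, with quadratic part $z^2$, slice by $\langle y^3,y^4,zy^3\rangle$. In corank 2 the cubic part must be non-reduced.

\medskip\noindent
{\it The pair $(4,5)$.} Here $a=\frac76$ and we need $c\ge11$. By Lemma \ref{lem:rules}(b) and \eqref{fine}, the bad cubics have codimension at least 5.

Suppose first that the cubic surface has a smooth point with nondegenerate second fundamental form. In suitable coordinates $(x,y,v,z)$, the lowest part of $C$ for the weights $(0,\frac12,\frac12,1)$ is $C_0=x^2z+xyv$. It suffices to show that $\phi(C_0)\ge6$. Take
$$
   L=\langle z^4,\ z^3(y+v),\ z^5,\ z^2(y^2+v^2),\ z^4(y+v),\ z^6\rangle .
$$
The form $C_0$ has weight 1 for the weights $(\frac{1-t}2,\frac{1+t}4,\frac{1+t}4,t)$, whose sum is $1+t$. The six generators have weight 1 for $t=\frac14,\frac3{13},\frac15,\frac15,\frac3{17},\frac16$. We choose the largest $t$ belonging to a generator present in $h$.

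On $z=0$ the principal part is singular only along the $y$-axis and the $v$-axis. The transversal type there is $xv+z^e$ with $e\le6$, of exponent at least $\frac76$. On $z=1$, the surfaces $x^2+xyv+b=0$ and $x^2+xyv+b(y+v)=0$ are smooth for $b\ne0$. The function $x^2+xyv+b(y^2+v^2)+b'$ with $b\ne0$ has only nondegenerate critical points. Hence $\phi(C_0)\ge6$.

If there is no such point, every component of the surface is developable. Tangent developables of non-planar curves have degree at least 4. So the surface is a cone, or the union of a quadric cone and a plane. The cones have codimension 7, and the latter unions have codimension 8.

If some plane section $C(x_1,x_2,x_3)$ has exponent at least 1, slicing by $\langle z^4,z^5,z^6\rangle$ gives $\phi\ge3$. This settles the unions that are not cones, and the cones over singular plane cubics of exponent at least 1. For a cone over a smooth cubic we add $\ell(x)z^3$, with a general linear form $\ell$. The polynomial $C+\ell z^3$ has an isolated singularity and weight sum $\frac{11}9$, so $\phi\ge4$. The cones over cubics of exponent less than 1 have codimension at least $7+h_3(3,3)\ge9$. If they are reduced, then $\phi\ge c'(2,3)\ge2$. The non-reduced cubics have codimension 13.

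\medskip\noindent
{\it The pairs $(K-1,K)$ with $6\le K\le10$.} We need $c\ge2K+1$. Apply Lemma \ref{lem:rules}(c) with $N=2$. Slice $E_2$ by the polynomials $P(y)+u^2R(y)$, where $y\in\bC^{K-2}$, $P$ has terms of degrees 2 and 3, and $\deg R\le4$. We must show that the bad ones have codimension at least $2K$.

If $R(0)\ne0$, then $P$ is $K$-bad by (M1), and Lemma \ref{lem:cubic} gives codimension at least $B(K)\ge2K$.

Now let $R(0)=0$, which is one condition, and let $P$ have corank $j$. Slicing as in \eqref{corank}, we are left with $C(y)+u^2R(y)$, where $y\in\bC^j$ and $C$ is a cubic form. The threshold becomes $a'=\frac{j+1}2-\frac K6$, which must be positive, so $j\ge2$. Let $c''$ be the codimension of $\{\alpha<a'\}$ in this space. We need
$$
   c''\ge2K-1-T_j .
$$
Note that $\alpha<a'$ implies $\alpha(C)<a'$. The fibers over $C$ are cones under scaling of $u$, so we may degenerate $C$ as in Lemma \ref{lem:rules}(d). For two of the variables $y_i$, let $\Lambda$ be the span of the eight monomials $u^2y_i^sy_{i'}^{s'}$ with $s,s'\le2$ and $(s,s')\ne0$. Its nonzero elements have exponent at least $\frac12$.

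\begin{itemize}
\item $j=2$. Then $K=6,7,8$, $a'=\frac12,\frac13,\frac16$, and we need $c''\ge8,10,12$. For $K=6$ slice by $\Lambda$. For $K=7,8$ add the four cubic monomials in $y$.

\item $j=3$. We need $c''\ge2K-7$. If $K\ge9$, then $a'\le\frac12$, and we slice by the 22 monomials $u^2y^\gamma$ with $1\le|\gamma|\le4$ and all $\gamma_i\le2$. If $K=7,8$, then $a'\le\frac56$ and $C$ is singular. The case $C=0$ has codimension 10. Otherwise we degenerate $C$ to $y_1^3$ and slice by $\Lambda$ in $y_2,y_3$, which gives $1+8$. If $K=6$, then $a'=1$. The non-reduced $C$ have codimension 5. The reduced bad ones have codimension at least $h_3(3,3)\ge2$. We degenerate them to $y_1^3+y_2^3$ and slice by $u^2\langle y_3,y_3^2,y_3^3\rangle$, which gives $2+3$.

\item $j=4$. We need $c''\ge2K-11$. If $K\ge8$, then $a'\le\frac76$ and $C$ is singular. The non-reduced $C$ have codimension 13. For the reduced ones we slice by $\Lambda$ in $y_3,y_4$, which gives $1+8$. If $K=7$, then $c''\ge h_3(4,4)\ge3$. If $K=6$, then $c''\ge1$, because $\sum y_i^3+u^2y_1$ has exponent at least $\frac53>a'$.

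\item $j\ge5$. Nothing is needed unless $j=5$ and $K\ge9$. In that case $c''\ge h_3(5,K-3)\ge1+B(K-6)\ge7$, while at most 4 is required.
\end{itemize}
This proves Lemma \ref{lem:tech}. $\;\Box$

\end{document}
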